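\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ddr}{d_{\mathrm{dR}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hyp}{hyp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Quantization of Poisson vertex algebras of arbitrary rank}
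\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Poisson $\lambda$-bracket on an algebra of differential polynomials
can be quantized to a vertex algebra if it is regular outside codimension four,
and that every finitely generated Poisson vertex algebra without zero divisors
can be quantized after inverting one element.
The bracket may be degenerate, and its whole center survives the quantization.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A family of vertex algebras that becomes commutative at $\hbar=0$
has a Poisson vertex algebra (PVA) as its limit.
The cohomology theory of \cite{BDSHK19} is organized around this degeneration.
The chiral complex $W_{\mathrm{ch}}$ is compared with the classical complex $W_{\mathrm{cl}}$.
The latter was related to the differential Harrison complex by
Bakalov, De Sole, Kac and Vignoli \cite{BDSKV19}, and for differential polynomials
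it has the same cohomology as the variational Poisson complex \cite{BDSHKV21}.

This paper concerns the opposite passage: given a PVA $V$, find a family $V_\hbar$
of vertex algebras with limit $V$. The problem was posed in \cite{BD04,Li04}.
The obstructions to solving it order by order lie in the classical cohomology \cite{BN26}.
Tamarkin \cite{Tam02} conjectured a chiral version of Kontsevich's formality theorem,
which would remove them for free differential algebras.
This conjecture was recently disproved, by an obstruction argument in the third variational
Poisson cohomology \cite{FCF26}. So one has to ask which brackets can be quantized.

The known positive answers treat particular families.
They include linear brackets, classical $W$-algebras (see \cite{GWB26} for a recent approach),
arc spaces of cotangent bundles with vanishing second Chern character \cite{GMS04},
and arc spaces of affine symplectic varieties with $H^4_{\mathrm{dR}}=0$ \cite{BN26}.
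We give a general answer, which involves only the way in which the rank of the bracket varies.

Let $\Omega$ be the module of K\"ahler differentials of $V$.
The $\lambda$-bracket defines a map of $V[\partial]$-modules
\begin{equation}\label{eq:introH}
H\colon\Omega\longrightarrow\Omega^*\,,
\end{equation}
which for differential polynomials is the Hamiltonian operator.
We call the bracket \emph{regular} if $\coker H$ is an extension of a projective $V[\partial]$-module
by a module that is finitely generated and projective over $V$ (Definition \ref{def:regular}).
This is the analogue of constant rank.
The projective part records the degeneracy of $H$, and the finite part comes from its order.
Our main result, Theorem \ref{thm:main} in Section \ref{sec:main}, contains the following two statements.
\begin{enumerate}[(1)]
\item
Every Poisson $\lambda$-bracket on an algebra of differential polynomials
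that is regular outside codimension $4$ has a quantization.
\item
Every finitely generated PVA without zero divisors has a quantization after one element is inverted.
It need not be freely generated or smooth, and its bracket may have any rank.
\end{enumerate}
In both cases the center of $V_\hbar$ is $Z(V)[[\hbar]]$, where $Z(V)$ is the center of $V$.
Thus a polynomial bracket with no quantization must fail to be regular in codimension at most $3$,
and an arbitrary bracket is unobstructed at the generic point.

The proof has three steps. First, we show that a regular PVA is induced by a canonical symplectic algebroid.
The image of $H$ is a skew-Hermitian lattice over $V[\partial]$, which in general is not self-dual.
Its discriminant module turns out to be dual to a quadratic Lie algebra.
Gluing the lattice to the current algebra of this Lie algebra, taken with the opposite form,
gives a self-dual lattice that still carries a differential.
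Second, we quantize symplectic algebroids by a Fedosov construction, in which a single anomaly appears.
Third, we show that this anomaly vanishes, because the kernel of $H$ has a flat connection along the leaves.

Several of these ideas have finite-dimensional models.
The second step follows Fedosov \cite{Fed94}, who also treated regular Poisson manifolds,
and Nest and Tsygan \cite{NT01}, who treated symplectic Lie algebroids;
see \cite{BK04} for the algebraic setting.
A chiral version was suggested in \cite{BN26},
and Maurer--Cartan equations in free field algebras were studied in \cite{Li16}.
The anomaly plays the role of the second Chern character in \cite{GMS04},
and its vanishing is a form of Bott's theorem \cite{Bot70}.
The gluing is modeled on that of integral lattices \cite{Nik79}.
The quadratic Lie algebra is an analogue of the vacuum preserving algebra of \cite{BW92}.
We also use Jouanolou's device \cite{Jou73}.

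We do not settle the problem for all brackets that degenerate in codimension at most $3$.
Two families of such brackets are quantized in Section \ref{ssec:examples}.
One consists of the Jacobian brackets of smooth plane curves of degree at least $4$,
and gives nonlinear analogues of the affine vertex algebra of $\mf{sl}_2$ at the critical level.
The Feigin--Frenkel theorem \cite{FF92} itself lies in codimension $3$ and is not covered.

All vector spaces are over a field $\mb F$ of characteristic $0$, and all PVAs are purely even.

\section{Lattices and the variational Poisson complex}\label{sec:lattices}

This section collects the linear algebra of differential operators that we need,
and fixes the terminology for PVAs.

\subsection{Modules over $V[\partial]$}

Let $V$ be a commutative unital differential algebra without zero divisors,
with field of fractions $K$, and let $\mc D=V[\partial]$.
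This is an Ore domain, and its skew field of fractions $\mb D$ embeds in $K((\partial^{-1}))$.
We write $A^*$ for the formal adjoint of $A$, and $\Res A$ for the coefficient of $\partial^{-1}$.

Modules are left $\mc D$-modules. Tensor, symmetric and exterior products are over $V$,
with $\partial$ acting by the Leibniz rule, and $N/\partial$ stands for $N/\partial N$.
Torsion means $\mc D$-torsion.
A map $\varphi$ is \emph{antilinear} if $\varphi(Ap)=\varphi(p)A^*$.
The antilinear maps $P\to\mc D$ form a module $P^*$, with $(A\varphi)(p)=A\varphi(p)$.

\begin{lemma}\label{lem:modules}
Let $P$ be a projective module.
\begin{enumerate}[(a)]
\item
If a module $N$ is projective over $V$, then $P\otimes N$ is a projective module.
In particular it is torsion free, and $\partial$ is injective on it.
\item
If $P$ is finitely generated, then $(P\otimes N)/\partial\simeq\Hom_{\mc D}(P^*,N)$,
via $p\otimes n\mapsto(\varphi\mapsto\varphi(p)n)$.
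\item
If $P\subset P'$ with $P'$ projective, then $\Lambda^nP/\partial\to\Lambda^nP'/\partial$
is injective for $n\geq2$.
\item
For a module, being finitely generated and projective is a local property on $\Spec V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from $\Hom_{\mc D}(P\otimes N,-)=\Hom_{\mc D}(P,\Hom_V(N,-))$.
Part (b) is clear for $P=\mc D$.
Note that $(P\otimes N)/\partial=P\otimes_{\mc D}N$, where $P$ is made a right module by means of $*$.
For (c), replace $P$ by $P'$ in one factor of $P^{\otimes n}$ at a time.
Each step is injective modulo $\partial$, since the product of the other factors is flat by (a).
For (d), a module $P$ that is locally finitely generated and projective
is finitely presented and flat over $V$.
Then $\operatorname{Tor}_1^{\mc D}(N,P)$ is the kernel of $\partial$ on $N\otimes P$,
which vanishes locally. So $P$ is flat, hence projective.
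\end{proof}

\subsection{Lattices}\label{ssec:lattices}

A \emph{skew-Hermitian form} on a module is a biadditive pairing such that
$$
(Ax,By)=A\,(x,y)\,B^*\,,\qquad (x,y)^*=-(y,x)\,.
$$
If it takes values in $\mc D$, we write $\langle x_\lambda y\rangle\in V[\lambda]$ for the symbol of $(y,x)$.

Consider a finite-dimensional $\mb D$-vector space with a nondegenerate skew-Hermitian form.
A \emph{lattice} is a finitely generated projective $\mc D$-submodule $P$ that spans it.
The dual lattice is $P^\vee=\{x\mid(x,P)\subset\mc D\}$.
The map $x\mapsto(x,\cdot)$ identifies $P^\vee$ with $P^*$, and $P^{\vee\vee}=P$.
We call $P$ \emph{self-dual} if $P^\vee=P$.
For any finitely generated projective $P$, the module $\hyp P=P\oplus P^*$ is a self-dual lattice,
with isotropic summands and $(\varphi,p)=\varphi(p)$.

Suppose that $P^\vee\subset P$. By Lemma \ref{lem:modules}(b), the composite
$P^*\simeq P^\vee\subset P$ is an element of $(P\otimes P)/\partial$.
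It is skewsymmetric, and we call it the \emph{canonical element}
$$
\omega_P\in\Lambda^2P/\partial\,.
$$
If $\{e_i\}$ is a basis of $P$ and $(e^i,e_j)=\delta_{ij}$, then $\omega_P=\sum e_i\otimes e^i$.
The canonical element is additive in orthogonal sums,
and an inclusion of lattices $P\subset P'$ sends $\omega_P$ to $\omega_{P'}$.

\subsection{The variational Poisson complex}

Now let $V$ be a PVA. Its module $\Omega$ of K\"ahler differentials has a unique
skew-Hermitian form with $\langle\ddr a\,_\lambda\,\ddr b\rangle=\{a_\lambda b\}$.
Put $T=\Omega^*$, and define the map \eqref{eq:introH} by $H\alpha=(\alpha,\cdot)$.

Assume that $\Omega$ modulo its torsion is finitely generated and projective.
Then $\Lambda^nT$ is the space of skewsymmetric sesquilinear maps
$V^{\otimes n}\to V[\lambda_1,\dots,\lambda_n]$ that satisfy the Leibniz rules.
So $\Lambda T$ is the basic variational Poisson complex.
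By Lemma \ref{lem:modules}(b), for $n\geq1$ the space $\Lambda^nT/\partial$
embeds in the variational complex itself.
We use the following standard facts \cite[Section 1.4]{BD04}, \cite{DSK13,BDSK20}.

\begin{proposition}\label{prop:basic}
The differential $d$ of $\Lambda T$ is a derivation of the exterior product,
commutes with $\partial$, and satisfies $da=H(\ddr a)$ for $a\in V$.
The element of $\Lambda^2T/\partial$ defined by $H$ is closed.
\end{proposition}

The last statement is the Jacobi identity. Note that $a\in Z(V)$ if and only if $da=0$.

\begin{definition}\label{def:regular}
A PVA $V$ without zero divisors is \emph{regular} if $\Omega$ modulo torsion is finitely generated and projective,
and $\coker H$ has a submodule $Q$ such that $Q$ is finitely generated and projective over $V$,
while $(\coker H)/Q$ is projective over $\mc D$.
\end{definition}

In this case $Q$ is the torsion submodule of $\coker H$.

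\begin{definition}
A \emph{quantization} of $V$ is a topologically free $\mb F[[\hbar]]$-module $V_\hbar$
with $\mb F[[\hbar]]$-bilinear $n$-th products, $n\in\mb Z$, such that
each $V_\hbar/\hbar^NV_\hbar$ is a vertex algebra,
the $\lambda$-bracket is divisible by $\hbar$, and
$V_\hbar/\hbar V_\hbar$ with the bracket $\hbar^{-1}[\cdot\,_\lambda\,\cdot]$ is the PVA $V$.
It \emph{preserves the center} if the inclusion $Z(V)\subset V$ lifts to an isomorphism
of differential algebras from $Z(V)[[\hbar]]$ onto the center of $V_\hbar$.
\end{definition}

\section{Quantization of symplectic algebroids}\label{sec:fedosov}

In this section we carry out the Fedosov construction for vertex algebras.
The base is a differential algebra $\mc O$ without zero divisors, and $\mc D=\mc O[\partial]$.

\subsection{Algebroids}

\begin{definition}\label{def:algebroid}
An \emph{algebroid} is a finitely generated projective module $E$,
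together with a derivation $d$ of degree $1$ of $\mc B=\Lambda E$
such that $d^2=0$ and $d\partial=\partial d$.
A \emph{presymplectic structure} on it is a direct summand $S\subset E$,
with a form that makes $S$ a self-dual lattice,
such that the ideal $(S)\subset\mc B$ is stable under $d$, and $d\omega_S=0$ in $\mc B/\partial$.
We then put
$$
\mc A=\mc B/(S)=\Lambda(E/S)\,.
$$
The algebroid is \emph{symplectic} if $S=E$. In that case $\mc A=\mc O$.
\end{definition}

Here $\mc B$ is the de Rham complex of the Lie$^*$ algebroid $E^*$ in the sense of \cite{BD04}.
On $H^0(\mc A)=\{a\in\mc O\mid da\in S\}$ we define the \emph{induced bracket}
\begin{equation}\label{eq:induced}
\{a_\lambda b\}=\langle da\,_\lambda\,db\rangle\,.
\end{equation}

A \emph{connection} on a module $P$ is a map $\nabla\colon P\to E\otimes P$
that commutes with $\partial$ and satisfies $\nabla(ap)=da\otimes p+a\nabla p$.
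It is \emph{flat} if its extension to $\mc B\otimes P$ squares to zero.
A free module has a flat connection.
Hence every finitely generated projective $P$ has a connection, and this induces one on $P^*$.
If $P$ is self-dual, the average of a connection and its dual is compatible with the form.

\subsection{The Weyl vertex algebra}

Let $P$ be a self-dual lattice. Let $\mc W(P)$ be the vertex superalgebra over $\mb F[\hbar]$
generated by the differential algebra $\mc B$, which is central,
and by even elements $y(p)$, linear in $p\in P$, with the relations
$$
y(ap)=\,:\!a\,y(p)\!:\,,\qquad y(\partial p)=\partial y(p)\,,\qquad
[y(p)_\lambda y(p')]=\hbar\langle p_\lambda p'\rangle\,,
$$
for $a\in\mc O$. It is graded by the \emph{degree} coming from $\mc B$.
It is also graded by a \emph{weight}, which is $0$ on $\mc B$, $1$ on $y(P)$, and $2$ on $\hbar$.
All $n$-th products respect both gradings.
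We write degrees as superscripts and weights as subscripts.

\begin{lemma}\label{lem:pbw}
For the filtration by the number of factors $y$, we have
$\gr\mc W(P)=(\mc B\otimes\Sym P)[\hbar]$.
\end{lemma}
\begin{proof}
The normally ordered product is commutative and associative on $\gr\mc W(P)$,
so the right-hand side maps onto it.
Write $P$ as a summand of $\mc D^n$, and extend the form by zero.
The map $p\mapsto p+\frac12(p,\cdot)$ embeds $P$ isometrically as a summand of $\hyp\mc D^n$.
It gives a homomorphism from $\mc W(P)$ to the tensor product of $\mc B$
with the $\beta\gamma$-system of rank $n$ over $\mb F[\hbar]$.
The associated graded of the target is $(\mc B\otimes\Sym\hyp\mc D^n)[\hbar]$,
which proves injectivity.
\end{proof}

In particular, $\mc W(P)$ is free over $\mb F[\hbar]$ and commutative modulo $\hbar$. So
$$
\mf l=\mc W(P)/\partial\,,\qquad [x,x']=\hbar^{-1}x_{(0)}x'\,,
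$$
is a Lie superalgebra. Its bracket has weight $-2$, and the same formula defines
an action $\ad$ of $\mf l$ on $\mc W(P)$ by derivations.
By Lemma \ref{lem:modules}(a), $(\mc B/\partial)[\hbar]$ is a subspace of $\mf l$, and it is central.
Since $P$ is self-dual, Lemma \ref{lem:modules}(b) shows that the action on $y(P)$ identifies
$$
\mf l_1=(\mc B\otimes P)/\partial\quad\text{with}\quad\Hom_{\mc D}(P,\mc B)\,,
$$
and identifies $\mf l_2/\hbar(\mc B/\partial)=(\mc B\otimes\Sym^2P)/\partial$
with the $\mc B[\partial]$-linear endomorphisms of $\mc B\otimes P$ that are skew for the form.

\subsection{The anomaly}

A compatible connection on $P$ respects the defining relations of $\mc W(P)$.
So it extends to an odd derivation $\nabla$ of weight $0$, equal to $d$ on $\mc B$.
By the above, $\nabla^2=\ad R$ for some $R\in\mf l^2_2$, unique modulo $\hbar(\mc B^2/\partial)$.
Since $\ad(\nabla R)=[\nabla,\nabla^2]=0$, we have
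\begin{equation}\label{eq:anomaly}
\nabla R=\hbar\eta\,,\qquad\eta\in\mc B^3/\partial\,.
\end{equation}
Moreover $\hbar\,d\eta=[R,R]=0$. For any $\Xi$ of degree $1$, the Jacobi identity gives
\begin{equation}\label{eq:bianchi}
(\nabla+\ad\Xi)\bigl(R+\nabla\Xi+\tfrac12[\Xi,\Xi]\bigr)=\nabla R\,.
\end{equation}
Any other compatible connection is $\nabla+\ad\Xi$ with $\Xi\in\mf l^1_2$.
Hence the class $\eta(P)\in H^3(\mc B/\partial)$ of $\eta$ does not depend on the choices.
For an arbitrary finitely generated projective module $P$, define
$$
\ch(P)=\eta(\hyp P)\in H^3(\mc B/\partial)\,.
$$

\begin{lemma}\label{lem:ch}
The class $\ch(P)$ is additive in short exact sequences of finitely generated projective modules,
and vanishes if $P$ has a flat connection.
If $P$ is a self-dual lattice, then $\ch(P)=2\eta(P)$.
\end{lemma}
\begin{proof}
For an orthogonal sum we can take $R=R_1+R_2$, so $\eta$ is additive.
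Exact sequences of projective modules split, so $\ch$ is additive.
A flat connection on $P$ gives a flat compatible connection on $\hyp P$, and then we can take $R=0$.

Let $P^-$ be $P$ with the opposite form. There is an isomorphism $\mc W(P^-)\to\mc W(P)$
that fixes $\mc B$ and $y(P)$ and sends $\hbar$ to $-\hbar$.
It reverses the bracket of $\mf l$, so it sends a curvature $R^-$ to $-R$.
Both sides of \eqref{eq:anomaly} change sign, and therefore $\eta(P^-)=\eta(P)$.
Finally, the diagonal and the antidiagonal are complementary isotropic submodules of $P\oplus P^-$,
so $P\oplus P^-\simeq\hyp P$.
\end{proof}

\subsection{The Fedosov differential}

\begin{theorem}\label{thm:fedosov}
Consider a presymplectic algebroid such that
$$
\ch(S)=0\,,\qquad H^1(\mc A)=0\,,\qquad H^2(\mc A/\partial)=0\,.
$$
Then $H^0(\mc A)$, with the bracket \eqref{eq:induced}, is a PVA and has a quantization.
If all its central elements satisfy $da=0$, the quantization preserves the center.
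\end{theorem}

Put $\mc W=\mc W(S)$. Let $\Theta\in\mf l^1_1$ correspond to the inclusion $S\subset\mc B^1$,
and let $\delta=\ad\Theta$. Thus $\delta$ has weight $-1$, vanishes on $\mc B$, and $\delta y(s)=s$.
The element $\frac12[\Theta,\Theta]$ is a scalar multiple of $\omega_S$.
So it is central and closed, and $\delta^2=0$.

In the next lemma, $(\mc X,\mc B_{\mc X},\mc A_{\mc X})$ stands for either
$(\mc W,\mc B,\mc A)$ or $(\mf l,\mc B/\partial,\mc A/\partial)$.

\begin{lemma}\label{lem:koszul}
\begin{enumerate}[(a)]
\item
Every $\delta$-cocycle of $\mc X$ is a coboundary plus an element of $\mc B_{\mc X}[\hbar]$.
An element of $\mc B_{\mc X}[\hbar]$ is a coboundary if and only if
its image in $\mc A_{\mc X}[\hbar]$ is zero.
\item
Let $\nabla'$ be an odd $\mb F[\hbar]$-linear derivation of $\mc W$ of weight $0$,
which extends $d$ and anticommutes with $\delta$.
Let $x\in\mc X^p_{2k}$ satisfy $\delta x=0$ and $\nabla'x\in\delta\mc X$.
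If $H^p(\mc A_{\mc X})=0$, then $x=\delta u+\hbar^kda$
for some $u\in\mc X^{p-1}_{2k+1}$ and $a\in\mc B^{p-1}_{\mc X}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a complement to $S$ in $E$. It gives a $\partial$-stable decomposition $\mc B=\mc A\oplus(S)$.
The ideal $(S)$ consists of coboundaries.
Modulo $\hbar$, the complex $(\mc W,\delta)$ is the Koszul complex
$\mc A\otimes\Lambda S\otimes\Sym S$, whose cohomology is $\mc A$.
The differential preserves the sum of the degree and the weight,
and for a fixed sum the $\hbar$-adic filtration is finite.
Hence $\mc W/\mc A[\hbar]$ is acyclic.

This quotient is filtered by the modules $\mc A\otimes\Lambda^iS\otimes\Sym^jS$ with $i+j>0$.
So $\partial$ is injective on it, by Lemma \ref{lem:modules}(a).
Therefore it remains acyclic modulo $\partial$,
and $(\mc A/\partial)[\hbar]\to\mf l$ is a quasi-isomorphism as well. This proves (a).

For (b), write $x=\delta u+\hbar^k\varphi$ with $\varphi\in\mc B^p_{\mc X}$.
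Then $\hbar^kd\varphi=\nabla'x+\delta\nabla'u$ is a coboundary.
So the image of $\varphi$ in $\mc A_{\mc X}$ is closed, hence exact.
Thus $\varphi-da$ is a $\delta$-coboundary for some $a$.
\end{proof}

By part (a), every $\delta$-cocycle of odd weight is a coboundary.

\begin{proof}[Proof of Theorem \ref{thm:fedosov}]
Choose a compatible connection $\nabla$ on $S$. By Lemma \ref{lem:ch}, $\eta(S)=0$.
After adding a central element to $R$, we may assume that $\nabla R=0$.
Let $\widehat{\mc W}$ be the completion of $\mc W$ with respect to the weight.
For $\Xi=\Theta+\sum_{k\geq2}\Gamma_k$ with $\Gamma_k\in\mf l^1_k$, put
$$
\mathsf D=\nabla+\ad\Xi\,,\qquad \Phi=R+\nabla\Xi+\tfrac12[\Xi,\Xi]\,.
$$
Then $\mathsf D$ is a derivation of $\widehat{\mc W}$ and $\mathsf D^2=\ad\Phi$.
By \eqref{eq:bianchi}, $\mathsf D\Phi=0$.
The component $\Phi_0=\frac12[\Theta,\Theta]$ is central and closed, so
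\begin{equation}\label{eq:bianchi2}
\mathsf D(\Phi-\Phi_0)=0\,.
\end{equation}

We first choose the $\Gamma_k$ so that $\Phi=\Phi_0$.
Suppose that $\Phi_j=0$ for $0<j<k$, where $k\geq1$.
The component of \eqref{eq:bianchi2} of weight $k-1$ says that $\delta\Phi_k=0$.
If $k$ is odd, then $\Phi_k=\delta u$, and we subtract $u$ from $\Gamma_{k+1}$.
If $k$ is even, then $\Phi_1=0$, which implies that $\nabla'=\nabla+\ad\Gamma_2$ anticommutes with $\delta$.
The component of \eqref{eq:bianchi2} of weight $k$ reads $\nabla'\Phi_k=-\delta\Phi_{k+1}$.
Since $H^2(\mc A/\partial)=0$, Lemma \ref{lem:koszul}(b) gives $\Phi_k=\delta u+\hbar^{k/2}da$.
We subtract $u$ from $\Gamma_{k+1}$, and the central element $\hbar^{k/2}a$ from $\Gamma_k$.
In both cases $\Phi_k$ becomes zero, and the lower components do not change.
In the limit we obtain $\mathsf D^2=0$.

Let $V_\hbar$ be the kernel of $\mathsf D$ in $\widehat{\mc W}^0$. It is closed under all $n$-th products.
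We claim that each $a\in H^0(\mc A)$ extends to an element
\begin{equation}\label{eq:tau}
\tau(a)=a-y(da)+(\text{terms of weight}\geq2)\in V_\hbar\,.
\end{equation}
For $x=a-y(da)$, the element $\mathsf Dx$ has no components of weight $\leq0$.
Suppose that its lowest component is $e$, of weight $k\geq1$.
From $\mathsf D^2=0$ we get $\delta e=0$ and $\nabla'e\in\delta\mc W$.
Since $H^1(\mc A)=0$, Lemma \ref{lem:koszul} gives $e=\delta u+\hbar^{k/2}da'$,
where the last term is absent for odd $k$.
Subtracting $u+\hbar^{k/2}a'$ from $x$ removes $e$.
Iterating proves the claim, and we choose $\tau$ to be $\mb F$-linear.

Conversely, the lowest component of a nonzero element of $V_\hbar$ is a $\delta$-cocycle of degree $0$.
So it equals $\hbar^ka$ with $a\in\mc O$.
The next equation says that $\hbar^kda$ is a $\delta$-coboundary, so $a\in H^0(\mc A)$.
It follows that $\tau$ extends to an isomorphism $H^0(\mc A)[[\hbar]]\to V_\hbar$,
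and that $\hbar^NV_\hbar$ consists of the elements of $V_\hbar$ of weight $\geq2N$.
Hence $V_\hbar/\hbar^NV_\hbar$ is a subalgebra of the vertex algebra $\mc W^0/\mc W^0_{\geq2N}$.

By \eqref{eq:tau}, the components of weight $0$ of $:\!\tau(a)\tau(b)\!:$ and $\partial\tau(a)$
are $ab$ and $\partial a$. Since $\mc O$ is central,
$$
[\tau(a)_\lambda\tau(b)]=\hbar\langle da\,_\lambda\,db\rangle+(\text{terms of weight}\geq3)\,.
$$
So $V_\hbar$ is a quantization of \eqref{eq:induced}.
Finally, an element $a\in\mc O$ with $da=0$ lies in $V_\hbar$ and is central there.
The reduction modulo $\hbar$ of a central element of $V_\hbar$ is central in the PVA.
The last assertion follows by induction on the order in $\hbar$.
\end{proof}

\section{Quantization of Poisson vertex algebras}\label{sec:main}

\subsection{Main theorem}

We say that a PVA $V$ is \emph{regular outside codimension $4$} if there is a regular sequence
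$f_1,\dots,f_4$ in $V$ such that each localization $V_{f_i}$ is regular.

\begin{theorem}\label{thm:main}
Let $V$ be a PVA without zero divisors.
\begin{enumerate}[(a)]
\item
If $V$ is finitely generated as a differential algebra, then there is $f\neq0$ in $V$
such that $V_f$ has a quantization.
\item
If $V$ is regular and $\Omega$ is a stably free $\mc D$-module, then $V$ has a quantization.
\item
If $V$ is an algebra of differential polynomials in finitely many variables,
and is regular outside codimension $4$, then $V$ has a quantization.
\end{enumerate}
In each case the quantization can be chosen to preserve the center.
\end{theorem}

The proof is given in Section \ref{ssec:proof}.
In Sections \ref{ssec:disc}--\ref{ssec:algebroid} we assume that $V$ is regular,
and we construct a symplectic algebroid that induces its bracket.

\subsection{The discriminant form}\label{ssec:disc}

Let $M=H(\Omega)$, and let $L\subset T$ be the preimage of $Q$. Then $L$ is a direct summand of $T$.
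Let $L'=\mc D\otimes_VQ$ be the module induced from the $V$-module $Q$, and put $\iota(q)=1\otimes q$.
The kernel $M'$ of the natural map $L'\to Q$ is also induced from $Q$, through the $V$-linear map
$j(q)=\partial\iota(q)-\iota(\partial q)$. We get exact sequences
\begin{equation}\label{eq:resolutions}
0\to M\to L\to Q\to0\,,\qquad 0\to M'\to L'\to Q\to0\,.
\end{equation}
By Schanuel's lemma, $M$ is finitely generated and projective.
We denote both maps to $Q$ by a bar, and fix a $V$-linear section $s\colon Q\to L$.

The kernel of $H$ is the radical of the form on $\Omega$.
So $M$ inherits a nondegenerate form, which extends to $\mb DM=\mb DL$.

\begin{lemma}\label{lem:disc}
We have $M^\vee=L$ and $(L,L)\subset V((\partial^{-1}))$. The formula
$$
b(\bar\ell_1,\bar\ell_2)=\Res\,(\ell_1,\ell_2)
$$
defines a symmetric $\partial$-invariant $V$-bilinear form on $Q$, which identifies $Q$ with $\Hom_V(Q,V)$.
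\end{lemma}
\begin{proof}
If $\ell\in L$, then $A\ell\in M$ for some $A\neq0$ in $\mc D$.
It follows that $(\ell,H\alpha)=\ell(\alpha)\in\mc D$, so $L\subset M^\vee$.
Conversely, $x\in M^\vee$ defines the element $\alpha\mapsto(x,H\alpha)$ of $T$.
This element is torsion modulo $M$, so it lies in $L$, and it equals $x$.

Fix $\ell\in L$ and put $A(q)=(\ell,sq)$. Since $\partial sq-s\partial q\in M$, we have
$A(q)\partial+A(\partial q)\in\mc D$. The orders of the $A(q)$ are bounded.
By descending induction on $n$, the coefficient of $\partial^n$ in every $A(q)$ lies in $V$.

Since $(L,M)\subset\mc D$, the form $b$ is well defined and $V$-bilinear.
It is symmetric because $\Res A^*=-\Res A$,
and $\partial$-invariant because $\Res[\partial,A]=\partial\Res A$.
If $b(\bar\ell,\cdot)=0$, then $\Res\bigl((\ell,\ell_1)\partial^n\bigr)=0$
for all $\ell_1\in L$ and $n\geq0$, so $\ell\in L^\vee=M$.

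Finally, let $g\in\Hom_V(Q,V)$. The conditions $\Res(\gamma(q)A^*)=g(Aq)$, for $A\in\mc D$,
define an antilinear map $\gamma\colon Q\to V((\partial^{-1}))/\mc D$.
As $L$ is projective, $\gamma$ lifts to an antilinear map $L\to V((\partial^{-1}))$.
The lift sends $M$ to $\mc D$, so it is $(\ell,\cdot)$ for some $\ell\in M^\vee=L$.
Then $g=b(\bar\ell,\cdot)$.
\end{proof}

Define a sesquilinear pairing $L'\times M'\to\mc D$ by $(\iota(q),j(q'))=b(q,q')$.
It is perfect by Lemma \ref{lem:disc}. Its restriction to $M'$ is
$$
(j(q),j(q'))=b(q,q')\partial+b(q,\partial q')\,,
$$
which is skew-Hermitian. So we obtain a form on $\mb DL'$ for which $(M')^\vee=L'$.
The operators $A(q')=(\iota(q),\iota(q'))$ satisfy $A(q')\partial+A(\partial q')=-b(q,q')$.
By the same descending induction, they have coefficients in $V$, and
\begin{equation}\label{eq:opposite}
\Res\,(\ell'_1,\ell'_2)=-b(\bar\ell'_1,\bar\ell'_2)\,,\qquad\ell_1',\ell_2'\in L'\,.
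\end{equation}
We glue the two lattices by setting
\begin{equation}\label{eq:S}
S=\bigl\{\ell+\ell'\in L\oplus L'\;\big|\;\bar\ell+\bar\ell'=0\bigr\}\,,
\end{equation}
where the sum $L\oplus L'$ is orthogonal. The projection to $L'$ gives an exact sequence
\begin{equation}\label{eq:Sseq}
0\to M\to S\to L'\to0\,.
\end{equation}

\begin{lemma}\label{lem:selfdual}
The module $S$ is a self-dual lattice.
\end{lemma}
\begin{proof}
It is a lattice by \eqref{eq:Sseq}. It contains $M\oplus M'$, so $S^\vee\subset L\oplus L'$.
Let $x=\ell+\ell'\in L\oplus L'$ and $z=\ell_1+\ell_1'\in S$.
Then $(x,z)\in V((\partial^{-1}))$, and \eqref{eq:opposite} gives
$\Res\,(x,z)=b(\bar\ell+\bar\ell',\bar\ell_1)$.
Since $S$ is stable under $\partial$, we have $x\in S^\vee$ exactly when all these residues vanish.
Here $\bar\ell_1$ runs over $Q$, so this means that $x\in S$.
\end{proof}

\begin{example}
For $\{u_\lambda u\}=\lambda$ we have $L=\mc D\theta$ and $M=\mc D\,\partial\theta$,
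with $du=\partial\theta$ and $(\theta,\theta)=-\partial^{-1}$.
Also $L'=\mc D\beta$ with $(\beta,\beta)=\partial^{-1}$.
In the basis $\partial\theta$, $\beta-\theta$, the Gram matrix of $S$ is
$\left(\begin{smallmatrix}\partial&1\\-1&0\end{smallmatrix}\right)$, which is invertible over $\mc D$.
\end{example}

\subsection{The quadratic Lie algebra}

\begin{lemma}\label{lem:subcomplex}
The subalgebras $\Lambda M\subset\Lambda L$ of $\Lambda T$ are stable under $d$, and $d\omega_L=0$.
\end{lemma}
\begin{proof}
The algebra $\Lambda M$ is generated by $V$ and $dV$, so it is stable.
Let $\ell\in L$, and choose $A=\sum a_n\partial^n\neq0$ with $A\ell\in M$. Then
$$
A\,d\ell=d(A\ell)-\sum da_n\wedge\partial^n\ell\in\Lambda^2L\,.
$$
The module $\Lambda^2T/\Lambda^2L$ is projective, hence torsion free, so $d\ell\in\Lambda^2L$.
The image of $\omega_L$ in $\Lambda^2T/\partial$ is the composite $T^*\to L^*\simeq M\subset T$,
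which is $H$ up to a sign. So $\omega_L$ is closed,
by Proposition \ref{prop:basic} and Lemma \ref{lem:modules}(c).
\end{proof}

Compose $d\colon L\to\Lambda^2L$ with the map $x\wedge x'\mapsto x\otimes\bar x'-x'\otimes\bar x$,
whose kernel is $\Lambda^2M$. The result vanishes on $M$, and defines a connection
$$
\nabla\colon Q\to L\otimes Q
$$
for the algebroid $L$. We use the same letter for the induced connections on
$\mf g=\Hom_V(Q,V)$ and on tensors.

Since $dV\subset M$, the reduction of $\nabla$ modulo $M$ is $V$-linear.
It is a map $Q\to\Lambda^2Q$ commuting with $\partial$,
so it defines a skewsymmetric $\partial$-invariant bracket on $\mf g$.
To fix the signs, take locally dual bases $q^a$ of $Q$ and $x_a$ of $\mf g$,
and sum over repeated indices:
\begin{equation}\label{eq:local}
\nabla q^a=C^a_b\otimes q^b\,,\qquad \bar C^a_b=f^a_{cb}\,q^c\,,\qquad [x_c,x_b]=f^a_{cb}\,x_a\,.
\end{equation}
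Let $(\cdot|\cdot)$ be the form on $\mf g$ inverse to $b$.

\begin{lemma}\label{lem:lie}
The connection $\nabla$ is flat, and it preserves the bracket and the form on $\mf g$.
The bracket satisfies the Jacobi identity, and the form is invariant.
\end{lemma}
\begin{proof}
The curvature is an element of $\Lambda^2L\otimes\End_VQ$ killed by $\partial$.
It is zero by Lemma \ref{lem:modules}(a).
Likewise, if $t$ is a tensor on $Q$ with $\partial t=0$, then $\partial\nabla t=0$, and so $\nabla t=0$.
This applies to the bracket and to the form.
Reducing the equation $\nabla t=0$ modulo $M$ shows that $t$ is invariant under $\ad\mf g$.
\end{proof}

\subsection{The algebroid of a regular PVA}\label{ssec:algebroid}

Regard the maps $s$ and $\iota$ as odd $\mf g$-valued elements
$\alpha=\alpha^a\otimes x_a\in L\otimes\mf g$ and $\beta=\beta^a\otimes x_a\in L'\otimes\mf g$.
By \eqref{eq:local}, the connection $\nabla^0=\nabla+\ad\alpha$ on $\mf g$ has coefficients in $M$.
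Also by \eqref{eq:local}, the element
$d\alpha^a-C^a_b\wedge\alpha^b+\frac12f^a_{cb}\,\alpha^c\wedge\alpha^b$
has zero image in $L\otimes Q$. This means that
\begin{equation}\label{eq:F}
F:=\nabla\alpha+\tfrac12[\alpha,\alpha]\in\Lambda^2M\otimes\mf g\,.
\end{equation}
Since $L'$ is an induced module, $d$ extends uniquely from $\Lambda L$ to a derivation of
$\Lambda(L\oplus L')$ that commutes with $\partial$ and satisfies
\begin{equation}\label{eq:MC}
\nabla\beta+\tfrac12[\beta,\beta]=0\,.
\end{equation}
Explicitly, $d\beta^a=C^a_b\wedge\beta^b-\frac12f^a_{cb}\,\beta^c\wedge\beta^b$.
By Lemma \ref{lem:lie}, $\nabla^2\beta=\frac12[[\beta,\beta],\beta]=0$ and $\nabla$ is flat on $\mf g$.
Hence $d^2=0$.

\begin{proposition}\label{prop:algebroid}
The subalgebra $\Lambda S$ is stable under $d$.
This makes $S$ a symplectic algebroid over $V$, which induces the bracket of $V$.
Its construction commutes with localization.
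For this algebroid, the module $L'$ has a flat connection.
If $\Omega$ is projective, so does the module $N=\ker H$.
\end{proposition}
\begin{proof}
By \eqref{eq:Sseq}, the module $S$ is generated by $M$ and the components of $\xi=\beta-\alpha$.
Subtracting \eqref{eq:F} from \eqref{eq:MC}, we get
$$
\nabla^0\xi=-\tfrac12[\xi,\xi]-F\,.
$$
As $\nabla^0$ has coefficients in $M$, this shows that $dS\subset\Lambda^2S$.

The canonical element $\omega_{L'}$ is a scalar multiple of $(\beta|\partial\beta)$,
because the components of $\partial\beta$ are the $j(q^a)$.
By \eqref{eq:MC} and Lemma \ref{lem:lie}, $d(\beta|\partial\beta)$ is a scalar multiple of
$$
3\,(\partial\beta\,|\,[\beta,\beta])=\partial\,(\beta\,|\,[\beta,\beta])\,.
$$
So $\omega_{L'}$ is closed. The image of $\omega_S$ in $\Lambda^2(L\oplus L')/\partial$
is $\omega_L+\omega_{L'}$. Hence $d\omega_S=0$,
by Lemmas \ref{lem:subcomplex} and \ref{lem:modules}(c).
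For $a\in V$ we have $da=H(\ddr a)\in M$, so the induced bracket is that of $V$.
Neither \eqref{eq:S} nor \eqref{eq:MC} involves the section $s$, so the construction is canonical.

The connection $\nabla+\ad\beta=\nabla^0+\ad\xi$ on the $V$-module $\mf g$ has coefficients in $S$,
and it is flat by \eqref{eq:MC}. Its dual on $Q$ extends uniquely to a flat connection
on $L'=\mc D\otimes_VQ$ that commutes with $\partial$.

Finally, $H$ extends to a morphism of differential graded algebras
from the de Rham complex $\Lambda\Omega$ onto $\Lambda M$.
Its kernel is the ideal $I$ generated by $N$, so $I$ is stable under $\ddr$.
The differential of $I/I^2=\Lambda M\otimes N$ is a flat connection on $N$, with coefficients in $M\subset S$.
\end{proof}

\subsection{Algebroids on an open subset}\label{ssec:open}

Let $V=\mb F[u_i^{(n)}]$ be a PVA of differential polynomials in finitely many variables.
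Let $f_1,\dots,f_m$ be nonzero elements of $V$,
and let $U\subset\Spec V$ be the union of the open sets $\Spec V_{f_i}$.
Suppose that we have symplectic algebroids over the $V_{f_i}$, which induce the bracket and agree on the overlaps.
Their exterior algebras form a sheaf $\mc C$ on $U$.

Adjoin to $\mc C$ free differential variables $t_1,\dots,t_m$ and their differentials $dt_1,\dots,dt_m$.
Divide by the ideal generated by $\sum f_it_i-1$ under $\partial$ and $d$,
and let $\mc B$ be the algebra of global sections of the result.
Then $\mc O=\mc B^0$ is the quotient of $V[t_i^{(n)}]$ by the differential ideal of $\sum f_it_i-1$.
The $f_i$ generate the unit ideal of $\mc O$, so $\Spec\mc O$ maps to $U$.
Over $V_{f_i}$ we can solve for $t_i$. So there $\mc B$ is the tensor product of $\mc C$
with the de Rham complex of $\mb F[t_j^{(n)}\mid j\neq i]$.

It follows that $\mc O$ has no zero divisors, and that $\mc B=\Lambda E$ for $E=\mc B^1$.
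The pullback $S$ of the given lattice is a submodule of $E$, with quotient $\Omega_{\mc O/V}$.
All three modules are finitely generated and projective, by Lemma \ref{lem:modules}(d).
The equation $d\omega_S=0$ holds locally.
It therefore holds globally, since $\Lambda^3E/\partial$ embeds in its localizations
by Lemma \ref{lem:modules}(b).
We have obtained a presymplectic algebroid, for which $\mc A$ is the relative de Rham complex of $\mc O$ over $V$.
Modules with flat connections on $U$ pull back to modules with flat connections for $E$.

\begin{lemma}\label{lem:open}
We have $H^p(\mc A)=H^p(U,\mc O_U)$, and the map $H^2(\mc A)\to H^2(\mc A/\partial)$ is surjective.
If $f_1,\dots,f_m$ is a regular sequence and $m\geq2$,
then $H^0(\mc A)=V$ and $H^p(\mc A)=0$ for $0<p<m-1$.
\end{lemma}
\begin{proof}
The \v Cech complex of $\mc A$ for the cover given by the $f_i$ is a resolution of $\mc A$,
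as the $f_i$ generate the unit ideal of $\mc O$.
After localizing at a product of some of the $f_i$, the complex $\mc A$ becomes a resolution
of the corresponding localization of $V$, by the Poincar\'e lemma.
This proves the first claim. The last one is the vanishing of local cohomology below the length of a regular sequence.

The kernel of $\partial$ on $\mc A$ lies in degree $0$, by Lemma \ref{lem:modules}(a).
So there is an exact sequence
$$
H^2(\mc A)\longrightarrow H^2(\mc A/\partial)\longrightarrow H^3(\mc A)
\stackrel{\partial}{\longrightarrow}H^3(\mc A)\,.
$$
Let $x\in H^3(U,\mc O_U)$ satisfy $\partial x=0$.
The partial derivatives act on the \v Cech complex, and $\partial/\partial u_i^{(n)}$ kills $x$ for large $n$.
Since $[\partial/\partial u_i^{(n+1)},\partial]=\partial/\partial u_i^{(n)}$, they all kill $x$.
So the annihilator of $x$ in $V$ is stable under all partial derivatives.
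It contains a power of $f_1$, hence it contains $1$, and $x=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:proof}

(a) The bracket extends to the field of fractions $K$, and $\Omega_K$ is finitely generated over $K[\partial]$.
Every finitely generated $K[\partial]$-module is the direct sum of a free module
and a module of finite dimension over $K$. Hence $K$ is regular.
Proposition \ref{prop:algebroid} gives a symplectic algebroid over $K$, with a basis $\theta_1,\dots,\theta_r$.

Choose a representative $\omega\in\Lambda^2S$ of $\omega_S$, and write $d\omega=\partial\chi$.
Let $u_1,\dots,u_\ell$ generate $V$ as a differential algebra.
Choose $f\neq0$ such that $V_f$ contains all coefficients of the Gram matrix and of its inverse,
and all coefficients of $du_i$, $d\theta_j$, $\omega$ and $\chi$.
Then $\bigoplus V_f[\partial]\theta_j$ is a symplectic algebroid over $V_f$ that induces its bracket.
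It is free, so $\ch(S)=0$ by Lemma \ref{lem:ch}.
Since $\mc A=V_f$ is concentrated in degree $0$, Theorem \ref{thm:fedosov} applies.

(b) Take the algebroid of Proposition \ref{prop:algebroid}. Again $\mc A=V$.
By \eqref{eq:Sseq} and the exact sequence $0\to N\to\Omega\to M\to0$,
\begin{equation}\label{eq:bott}
\ch(S)=\ch(\Omega)-\ch(N)+\ch(L')\,.
\end{equation}
The first term vanishes because $\Omega$ is stably free.
The other two vanish because $N$ and $L'$ have flat connections.
So Theorem \ref{thm:fedosov} applies.

(c) The algebroids of the regular PVAs $V_{f_i}$ agree on the overlaps,
and so do the modules $M$, $N$, $L'$ and the flat connections.
Apply the construction of Section \ref{ssec:open}, with $m=4$.
Equation \eqref{eq:bott} holds for the pullbacks to $\mc O$, and gives $\ch(S)=0$ as before.
By Lemma \ref{lem:open}, $H^0(\mc A)=V$ and $H^1(\mc A)=H^2(\mc A/\partial)=0$.
So Theorem \ref{thm:fedosov} applies once more.

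In all three cases central elements satisfy $da=0$, so the center is preserved.
\qed

\subsection{Examples}\label{ssec:examples}

If a Hamiltonian operator of order $n$ in $\ell$ variables has an invertible leading coefficient,
then $\coker H$ is free of rank $n\ell$ over $V$, and Theorem \ref{thm:main}(b) applies.

Next, a Poisson bracket $\pi$ on a smooth affine variety $X$ defines a PVA structure on functions on its arc space,
with $\{a_\lambda b\}=\pi(da,db)$ for functions $a,b$ on $X$.
A quantization of this PVA is called a \emph{chiral quantization} of $\pi$.
The PVA is regular, with $Q=0$, over the open set where $\pi$ has maximal rank.
So $\pi$ has a chiral quantization on a dense open subset of $X$.
If $X$ is an affine space and the rank drops only in codimension at least $4$,
it has one on all of $X$. We end with two cases in which the rank drops sooner.

\begin{corollary}\label{cor:log}
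Let $\pi$ be a polynomial Poisson bracket on $\mb F^{2n}$ whose Pfaffian is nonzero and square free.
Suppose that the divisor $Y$ of the Pfaffian is free (for instance, has normal crossings)
outside codimension $4$. Then $\pi$ has a chiral quantization.
\end{corollary}
\begin{proof}
Choose polynomials $f_1,\dots,f_4$ forming a regular sequence,
such that $Y$ is free on the complement $U_0$ of their common zeros.
The bivector $\pi$ is tangent to $Y$.
By Saito's criterion \cite{Sai80}, it is a nondegenerate form on the bundle $\Omega^1(\log Y)$ over $U_0$,
and its inverse is a closed logarithmic $2$-form.
The differential algebra generated by the logarithmic de Rham complex is thus
a sheaf of symplectic algebroids over the preimage $U$ of $U_0$ in the arc space.

The bundle $\Omega^1(\log Y)|_{U_0}$ extends to a coherent sheaf on $\mb F^{2n}$, so it has a finite free resolution.
Hence the module $S$ of Section \ref{ssec:open} has one too, and $\ch(S)=0$.
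Now apply Lemma \ref{lem:open} and Theorem \ref{thm:fedosov}.
\end{proof}

\begin{corollary}\label{cor:jacobian}
Let $\pi$ be a Poisson bracket on $\mb F^3$ whose coefficients are homogeneous of degree $e\geq3$
and have no common zero over $\overline{\mb F}$ except the origin.
Then $\pi$ has a chiral quantization that preserves the center.
In particular, this holds for
$$
\{u_1,u_2\}=\frac{\partial\varphi}{\partial u_3}\,,\qquad
\{u_2,u_3\}=\frac{\partial\varphi}{\partial u_1}\,,\qquad
\{u_3,u_1\}=\frac{\partial\varphi}{\partial u_2}\,,
$$
where $\varphi=0$ is a smooth plane curve of degree at least $4$, and then $\varphi$ lifts to a central field.
\end{corollary}
\begin{proof}
Apply Section \ref{ssec:open} with $f_i=u_i$ and $m=3$.
As in the proof of Theorem \ref{thm:main}(c), $\ch(S)=0$, $H^0(\mc A)=V$ and $H^1(\mc A)=0$.
The group $H^2(\mc A/\partial)$ need not vanish, but we show that the components used in the recursion do.

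Give $u_i^{(n)}$ the bidegree $(1,n)$, and $t_i^{(n)}$ the bidegree $(-1,n)$.
Let $d$ and $y$ preserve the bidegree, and give $\hbar$ the bidegree $(2-e,-1)$.
Then $\mc W$ is bigraded, with the $n$-th product of bidegree $(0,-n-1)$,
and the bracket of $\mf l$ has bidegree $(e-2,0)$.
In the proof of Theorem \ref{thm:fedosov} we can replace every choice by a homogeneous component,
so that $\nabla$ has bidegree $(0,0)$, and $R$, $\Xi$, $\Phi$ have bidegree $(2-e,0)$.
The step that removes $\Phi_{2k}$, for $k\geq1$, then uses only the component of $H^2(\mc A/\partial)$
of bidegree $\bigl((k-1)(e-2),\,k\bigr)$.

By Lemma \ref{lem:open}, $H^2(\mc A/\partial)$ is a quotient of
$$
H^2(U,\mc O_U)=(u_1u_2u_3)^{-1}\,\mb F[u_1^{-1},u_2^{-1},u_3^{-1}]
\otimes_{\mb F}\mb F[u_i^{(n)}\mid n\geq1]\,.
$$
Here an element of second degree $k$ has first degree at most $k-3$.
Since $(k-1)(e-2)\geq k-1$, the required components are zero.
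\end{proof}

\begin{thebibliography}{BDSHKV21}

\bibitem[BDSHK19]{BDSHK19}
B. Bakalov, A. De Sole, R. Heluani, V.G. Kac,
\emph{An operadic approach to vertex algebra and Poisson vertex algebra cohomology},
Jpn. J. Math. 14 (2019).

\bibitem[BDSHKV21]{BDSHKV21}
B. Bakalov, A. De Sole, R. Heluani, V.G. Kac, V. Vignoli,
\emph{Classical and variational Poisson cohomology},
Jpn. J. Math. 16 (2021), 203--246.

\bibitem[BDSK20]{BDSK20}
B. Bakalov, A. De Sole, V.G. Kac,
\emph{Computation of cohomology of Lie conformal and Poisson vertex algebras},
Selecta Math. 26 (2020).

\bibitem[BDSKV19]{BDSKV19}
B. Bakalov, A. De Sole, V.G. Kac, V. Vignoli,
\emph{Poisson vertex algebra cohomology and differential Harrison cohomology},
arXiv preprint (2019).

\bibitem[BD04]{BD04}
A. Beilinson, V. Drinfeld, \emph{Chiral algebras}, AMS Colloquium Publications 51, 2004.

\bibitem[BK04]{BK04}
R. Bezrukavnikov, D. Kaledin, \emph{Fedosov quantization in algebraic context},
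Mosc. Math. J. 4 (2004).

\bibitem[Bot70]{Bot70}
R. Bott, \emph{On a topological obstruction to integrability},
Proc. Sympos. Pure Math. 16 (1970).

\bibitem[BW92]{BW92}
P. Bowcock, G.M.T. Watts, \emph{On the classification of quantum $W$-algebras},
Nuclear Phys. B 379 (1992).

\bibitem[BN26]{BN26}
D. Butson, S. Nair, \emph{On the deformation theory of chiral quantizations}, arXiv:2606.27341.

\bibitem[DSK13]{DSK13}
A. De Sole, V.G. Kac, \emph{The variational Poisson cohomology}, Jpn. J. Math. 8 (2013).

\bibitem[FCF26]{FCF26}
\emph{Failure of chiral formality}, arXiv:2612.36115.

\bibitem[Fed94]{Fed94}
B. Fedosov, \emph{A simple geometrical construction of deformation quantization},
J. Differential Geom. 40 (1994).

\bibitem[FF92]{FF92}
B. Feigin, E. Frenkel,
\emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras},
Internat. J. Modern Phys. A 7, Suppl. 1A (1992).

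\bibitem[GWB26]{GWB26}
N. Garner, B.R. Williams, P.-H. Balduf,
\emph{The holomorphic-topological Poisson sigma model and quantization of affine $W$-algebras},
arXiv:2611.23377.

\bibitem[GMS04]{GMS04}
V. Gorbounov, F. Malikov, V. Schechtman,
\emph{Gerbes of chiral differential operators. II. Vertex algebroids}, Invent. Math. 155 (2004).

\bibitem[Jou73]{Jou73}
J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique},
Lecture Notes in Math. 341 (1973).

\bibitem[Li04]{Li04}
H. Li, \emph{Vertex algebras and vertex Poisson algebras}, Commun. Contemp. Math. 6 (2004).

\bibitem[Li16]{Li16}
S. Li, \emph{Vertex algebras and quantum master equation}, arXiv:1612.01292.

\bibitem[NT01]{NT01}
R. Nest, B. Tsygan,
\emph{Deformations of symplectic Lie algebroids, deformations of holomorphic symplectic structures,
and index theorems}, Asian J. Math. 5 (2001).

\bibitem[Nik79]{Nik79}
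V.V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications},
Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).

\bibitem[Sai80]{Sai80}
K. Saito, \emph{Theory of logarithmic differential forms and logarithmic vector fields},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980).

\bibitem[Tam02]{Tam02}
D. Tamarkin, \emph{Deformations of chiral algebras},
Proceedings of the ICM (Beijing, 2002), arXiv:math/0304211.

\end{thebibliography}

\end{document}
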